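\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharp stability of multiphase MCF beyond topology changes]
{Sharp stability of multiphase mean curvature flow beyond topology changes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study varifold-BV solutions to multiphase mean curvature flow in $\R^d$, $d\ge2$, that start at small relative energy $E_0$ from a smooth closed hypersurface. The phases are stable for all times if and only if the level set flow of the hypersurface does not fatten. The interfaces stay within space-time distance $C\sqrt{E_0}$ of that flow if and only if all of its singularities are spherical or cylindrical. In that case weak-strong uniqueness holds for all times, and the relative energy is $O(E_0)$ at every regular time. For flows that shrink to a round point we prove decay of the relative energy, up to a shift, with the optimal exponent $d-1+\frac4{d-1}$. In the plane this is the endpoint of the range obtained by Fischer, Hensel, Marveggio and Moser.
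\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The level set method \cite{ES,CGG} continues the mean curvature flow of a closed hypersurface through all of its singularities. It rests on the comparison principle, which is lost once there are three or more phases. For multiphase flows one works instead with Brakke flows \cite{Brakke}. These may lose mass at will, and Stuvard and Tonegawa \cite{ST} therefore coupled them to a transport equation for the phases. The resulting varifold-BV solutions exist for all times. They may contain hidden boundaries and interfaces of higher multiplicity.

Fischer, Hensel, Laux and Simon \cite{FHLS} used a relative energy to show that such solutions are unique and stable up to the first topology change of a strong solution; see also \cite{HL}. Fischer, Hensel, Marveggio and Moser \cite{FHMM} went past one singularity, the disappearance of an almost circular curve in the plane. They proved that, after a dynamic shift in space and time, the relative energy decays like $r^\alpha$ for every $\alpha<5$, where $r$ is the radius of the curve. To our knowledge this is the only stability estimate beyond a singularity for multiphase weak solutions. It uses Allard's theorem with an $L^2$ bound on the curvature, which suffices for curves but not in higher dimensions.

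In this paper the reference flow starts from an arbitrary smooth closed hypersurface in $\R^d$, and we determine exactly when it is stable among multiphase solutions. Qualitative stability is equivalent to non-fattening (Theorem~\ref{thm:general}). Stability at the rate $\sqrt{E_0}$ found in \cite{FHMM} is equivalent to all singularities being spherical or cylindrical (Theorem~\ref{thm:linear}). In particular, it holds through neckpinches. For round points we obtain the sharp decay exponent in every dimension, including $\alpha=5$ in the plane (Theorem~\ref{thm:round}).

We draw on several results and ideas from the two-phase theory. Two-phase weak solutions are compared with the level set flow in \cite{Ilm94,LU}. Hershkovits and White \cite{HW} proved non-fattening at singularities of mean convex type, and our barrier is a quantitative form of their gluing construction. Mean convex neighborhoods of cylindrical singularities were established in \cite{CHH} for $d=3$, in \cite{CHHW} for necks, and by Bamler and Lai \cite{BL} in general. Quantitative comparisons of nearby two-phase flows with cylindrical singularities also appear in \cite{DHS}. For the necessity of cylindrical singularities we apply Andrews' noncollapsing argument \cite{And,ALM} to approximating graphs, as Haslhofer and Kleiner \cite{HK} did for mean convex flows. The closest result in this direction is due to Colding and Minicozzi \cite{CM26}. In $\R^3$, and up to the first singular time, they show that the spacing of nearby level sets is comparable to the curvature at cylindrical singularities and outgrows it at all others. The rate at which a single smooth flow converges to a sphere is known from \cite{GH,Ses}.

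\section{Main results}\label{sec:main}

Throughout, $d\ge2$, $n:=d-1$ and $P\ge2$. A varifold-BV solution $(\mu,\chi)$ consists of the weight measures $\mu_t$ of a Brakke flow and of phase indicators $\chi=(\chi_1,\dots,\chi_P)$; see Definition~\ref{def:sol}. Its space-time support $Z$ is the closure of $\bigcup_{t\ge0}\supp\mu_t\times\{t\}$. We call the solution \emph{classical} near a point of $Z$ if, near that point, $Z$ is a smooth embedded mean curvature flow, $\mu_t$ is its area measure, and it separates phase $1$ from phase $P$. The solution is classical at time $t$ if this holds near every point of $Z$ at that time and $\chi_i(\cdot,t)=0$ for $1<i<P$.

We first recall the relative energy. Let $A\subset\R^d$ be bounded and open with smooth boundary, and let $s$ be the signed distance to $\partial A$, positive in $A$. Call $r>0$ \emph{admissible} if $r/2$ is a tubular neighborhood width of $\partial A$. Fix a smooth even function $\eta\ge0$, supported in $[-\frac14,\frac14]$, with $\eta(a)=1-a^2$ near $0$ and $\eta(a)<1$ for $a\neq0$. Fix a smooth odd nondecreasing function $\bar\vartheta$ that equals the identity near $0$ and is constant on $[\frac14,\infty)$. Put
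\[
\xi:=\eta(s/r)\nabla s,\quad \vartheta:=\bar\vartheta(s/r),\quad \psi:=\tfrac12(\chi_1-\chi_P),\quad \bar\psi:=\one_A-\tfrac12,\quad m:=\frac{d\nabla\psi}{d\mu},
\]
and
\begin{equation}\label{eq:E}
E_r[\mu,\chi|A]:=\int(1-\xi\cdot m)\,d\mu+\frac1r\int|\psi-\bar\psi|\,|\vartheta|\,dx .
\end{equation}
This is equivalent to the error functional of \cite{FHMM}; see Lemma~\ref{lem:coerc}.

Next we describe the reference flow. Fix a nonempty bounded open set $\Omega_0$ with smooth boundary and signed distance $s_0$. Let $u$ be the viscosity solution of
\[
\cL u:=\partial_tu-|\nabla u|\,\nabla\cdot\frac{\nabla u}{|\nabla u|}=0,\qquad u(\cdot,0)=s_0 .
\]
Put $\cM:=\{u=0\}\subset\R^d\times[0,\infty)$, $\bar\Omega(t):=\{u(\cdot,t)>0\}$ and $\bar\chi:=(\one_{\bar\Omega},0,\dots,0,1-\one_{\bar\Omega})$. The flow is smooth up to a first singular time $T_{\rm sing}$. We say that it \emph{fattens} if some time slice $\cM_t$ has positive Lebesgue measure.

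A point of $\cM$ is \emph{regular} if near it $\cM$ is a smooth embedded mean curvature flow with $u>0$ on one side and $u<0$ on the other. We write $\cR$ for the regular set, $\bar H$ for its mean curvature vector, $\cS:=\cM\setminus\cR$ for the compact singular set, and $\bar\mu_t:=\cH^n\llcorner\cR_t$. We shall use the condition
\begin{itemize}
\item[(R)] $\cS$ has $n$-dimensional parabolic Hausdorff measure zero.
\end{itemize}
Finally, fix an admissible scale $r_0$ for $\Omega_0$ and any time $t_1\in(0,T_{\rm sing})$, and let
\[
E_0:=E_{r_0}[\mu_0,\chi(\cdot,0)|\Omega_0].
\]
Constants may depend on $\Omega_0$, $r_0$ and $t_1$, but never on the weak solution.

\begin{theorem}[Stability beyond arbitrary singularities]\label{thm:general}
There are $\delta,C>0$ such that every varifold-BV solution with $E_0\le\delta$ has the following properties.
\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
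\item It is classical at all times $t\in(CE_0^{2/n},t_1]$.
\item For $t\ge t_1$ we have $|u|\le C\sqrt{E_0}$ on $Z$, and $\chi=\bar\chi$ on $\{|u|>C\sqrt{E_0}\}$.
\end{enumerate}
Moreover:
\begin{enumerate}[label=\roman*),leftmargin=0.8cm,start=3]
\item We have $\sup_{t\ge0}\|\chi(\cdot,t)-\bar\chi(\cdot,t)\|_{L^1}\to0$ along every sequence of solutions with $E_0\to0$ if and only if $\cM$ does not fatten.
\item Assume {\rm(R)}. Then $(\bar\mu,\bar\chi)$ is the only solution with $E_0=0$. Along every sequence of solutions with $E_0\to0$ we have $\mu_t\rightharpoonup\bar\mu_t$ for all $t$, and the total masses converge uniformly in $t$. Near each compact subset of $\cR\cap\{t>0\}$ the solutions are eventually classical and converge smoothly.
\end{enumerate}
For $d\le3$, condition {\rm(R)} holds whenever $\cM$ does not fatten.
\end{theorem}

A singular point of a Brakke flow is called \emph{cylindrical} if some tangent flow there is a multiplicity-one shrinking $\Sph^j\times\R^{n-j}$ with $1\le j\le n$. Thus spheres are included. The \emph{outer flow} is the Brakke flow with support $\partial\{u\ge0\}$; see \ref{A:outer} in the appendix. Distances in space-time are Euclidean distances in $\R^{d+1}$.

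\begin{theorem}[Linear stability characterizes cylindrical singularities]\label{thm:linear}
The following are equivalent.
\begin{enumerate}[label=(\alph*),leftmargin=0.8cm]
\item All singular points of the outer flow are cylindrical.
\item There are $\delta,C>0$ such that every varifold-BV solution with $E_0\le\delta$ satisfies
\begin{equation}\label{eq:linear}
\dist(X,\cM)\le C\sqrt{E_0}\qquad\text{for all }X\in Z\cap\{t\ge t_1\}.
\end{equation}
\end{enumerate}
In this case {\rm(R)} holds, and for $E_0$ small we also have
\begin{equation}\label{eq:reverse}
\dist(X,Z)\le C\sqrt{E_0}\qquad\text{for all }X\in\cM\cap\{t\ge t_1\}.
\end{equation}
Near a compact set $\mathcal K\subset\cR\cap\{t>0\}$, and for $E_0\le\delta(\mathcal K)$, the solution is classical and is the normal graph over $\cR$ of a function $h$ with
\begin{equation}\label{eq:graph}
\|h\|_{C^k(\mathcal K)}\le C(\mathcal K,k)\sqrt{E_0}\qquad\text{for all }k .
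\end{equation}
At every time $t$ with $\cM_t\ne\emptyset$ and $\cS_t=\emptyset$, before or after any number of singularities, and for every admissible $r$,
\begin{equation}\label{eq:after}
E_r[\mu_t,\chi(\cdot,t)|\bar\Omega(t)]\le C(t,r)\,E_0\qquad\text{if }E_0\le\delta(t,r).
\end{equation}
\end{theorem}

We say that the reference flow \emph{shrinks to a round point} $\bar x$ at time $T_{ext}$ if it is smooth on $[0,T_{ext})$ and $(\partial\bar\Omega(t)-\bar x)/\sqrt{T_{ext}-t}$ converges smoothly to the sphere $\Sph$ of radius $\sqrt{2n}$. This holds for every simple closed curve \cite{GH,Gra} and every convex hypersurface \cite{Hui84}. For such a flow let $r(t):=\kappa\sqrt{T_{ext}-t}$, with $\kappa$ so small that $r(t)$ is admissible for $\bar\Omega(t)$ at all times, and let $r_0:=r(0)$. Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $[0,T_{ext}/4]$ and $\zeta=1$ on $[T_{ext}/2,\infty)$.

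\begin{theorem}[Sharp decay up to shift at a round point]\label{thm:round}
Suppose that the reference flow shrinks to a round point, and let
\[
\alpha_d:=d-1+\frac4{d-1}.
\]
There are $\delta,C>0$ such that every varifold-BV solution with $E_0\le\delta$ is classical on an interval $(CE_0^{2/n},t_\chi)$, shrinks to a round point $\bar x+z_*$ at time $t_\chi$, and has $\mu_t=0$ for $t\ge t_\chi$. Moreover,
\begin{equation}\label{eq:shifts}
|z_*|+|t_\chi-T_{ext}|\le C\sqrt{E_0}.
\end{equation}
With $z(t):=\zeta(t)z_*$, $T(t):=t+\zeta(t)(T_{ext}-t_\chi)$ and $r_T(t):=r(T(t))$, we have for all $t\in[0,t_\chi)$
\begin{equation}\label{eq:decay}
E_{r_T(t)}\big[\mu_t,\chi(\cdot,t)\,\big|\,z(t)+\bar\Omega(T(t))\big]\le CE_0\Big(\frac{r_T(t)}{r_0}\Big)^{\alpha_d}.
\end{equation}
If $\Omega_0$ is a ball, then no choice of shifts $(z,T)$ yields \eqref{eq:decay} with a larger exponent.
\end{theorem}

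We add four comments.
\begin{itemize}[leftmargin=0.7cm]
\item For $d=2$, Theorem~\ref{thm:round} reaches the exponent $\alpha_2=5$, which is excluded in \cite[Theorem~1]{FHMM}, and the shifts are eventually constant. Our estimates carry a constant $C$ where those of \cite{FHMM} are stated with constant one.
\item The time $E_0^{2/n}$ in Theorem~\ref{thm:general} is optimal. A sphere of radius $\varrho$ added far from $\Omega_0$ has $E_0\simeq\varrho^n$ and survives for a time $\varrho^2/2n$. The same example shows why \eqref{eq:linear} requires $t\ge t_1$. Parallel hypersurfaces show that the power $\sqrt{E_0}$ is optimal.
\item Condition (a) holds for all curves, for all mean convex hypersurfaces \cite{W15}, and in $\R^3$ for all embedded two-spheres and for a dense set of surfaces \cite[Corollaries~1.3, 1.4]{BK}. On the other hand, smooth surfaces in $\R^3$ can fatten \cite{IW}.
\item The reference flow has no triple junctions, although the weak solutions may have them. For $d\ge4$ we do not know whether non-fattening alone makes $\mu_t$ unique. The preprint \cite{BK} enters the proofs only for the last sentence of Theorem~\ref{thm:general}, and the preprint \cite{BL} only for Theorem~\ref{thm:linear}.
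\end{itemize}

The notion of weak solution is that of \cite{ST,FHLS,FHMM}.

\begin{definition}[Varifold-BV solution]\label{def:sol}
Let $(\mu_t)_{t\ge0}$ be finite Radon measures on $\R^d$, and let $\chi\in C([0,\infty);L^1_{loc}(\R^d;\{0,1\}^P))$ with $\sum_i\chi_i=1$. The pair $(\mu,\chi)$ is a \emph{varifold-BV solution} if the following hold.
\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
\item For a.e.\ $t$, $\mu_t$ is the weight of an integral $n$-varifold with generalized mean curvature $H\in L^2(\mu_t)$, and $\int_0^\infty\!\int|H|^2\,d\mu_t\,dt<\infty$. For all $0\le t'<t''$,
\[
\int\phi\,d\mu_t\Big|_{t=t'}^{t=t''}\le\int_{t'}^{t''}\!\!\int\big(-\phi|H|^2+\nabla\phi\cdot H+\partial_t\phi\big)\,d\mu_t\,dt
\]
whenever $0\le\phi\in C_c^1(\R^d\times[0,\infty))$ or $\phi\equiv1$.
\item For a.e.\ $t$, $\frac12\sum_i|\nabla\chi_i(\cdot,t)|\le\mu_t$.
\item For each $i$, $\partial_t\chi_i+H\cdot\nabla\chi_i=0$ in the sense of distributions.
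\end{enumerate}
\end{definition}

The time continuity of $\chi$ only selects a representative, by iii). Item i) gives $\limsup_{t\downarrow t'}\int\phi\,d\mu_t\le\int\phi\,d\mu_{t'}$, so ii) holds for every $t\ge0$. By ii) and iii), $\chi$ is locally constant in space-time on the complement of $Z$.

\smallskip
\noindent\textbf{Notation.} Bars denote objects attached to the reference flow, never closures. A subscript $t$ on a space-time set denotes its time slice. We write $\nu$ for a unit normal and $\Delta_\nu f:=\Delta f-\nabla^2f(\nu,\nu)$. The results that we quote are stated in the appendix as \ref{A:mono}--\ref{A:BK}.

\section{Overview of the strategy}

We use the relative energy inequality only up to time $t_1$. By then it has forced the weak solution to be a two-phase flow close to the reference flow, and from then on the level sets of $u$ serve as barriers. The rate of stability is therefore decided by how fast $u$ grows away from $\cM$. This section states the intermediate results, which are proved in Sections~\ref{sec:ws}--\ref{sec:pert}.

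\subsection{Stability before the first singular time}
The functional $E_r$ scales like $r^n$, so we state its coercivity properties for $r=1$.

\begin{lemma}[Coercivity]\label{lem:coerc}
Let $r=1$, let $\frac12\sum_i|\nabla\chi_i|\le\mu$, and write $E:=E_1[\mu,\chi|A]$. The following hold with constants depending only on $d$ and an upper bound for $\cH^n(\partial A)$.
\begin{enumerate}[label=\roman*),leftmargin=0.8cm]
\item We have $|m|\le1$ and $\vartheta^2+(1-|m|^2)+|m-\xi|^2\le C(1-\xi\cdot m)$, $\mu$-almost everywhere.
\item If $E\le1$ and $\|\phi\|_{C^1}\le1$, then
\[
\|\psi-\bar\psi\|_{L^1}+\Big|\int\phi\,d\mu-\int_{\partial A}\phi\,d\cH^n\Big|\le C\sqrt E .
\]
\item Let $(\mu,\chi)$ be the two-phase configuration bounded by the normal graph of $h$ over $\partial A$, with $\|h\|_{C^1}$ small. Then $c\|h\|_{L^2}^2\le E\le C\|h\|_{C^1}^2$.
\item A change of the admissible scale changes $E$ by a factor controlled by the ratio of the scales. The functional $\tilde E$ of \cite{FHMM} satisfies $E\le C\tilde E$, and $\tilde E\le CE$ if $E\le1$.
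\end{enumerate}
\end{lemma}

\begin{proposition}[Stability on smooth time intervals]\label{prop:gronwall}
Let $t'<T_{\rm sing}$, and let $r$ be admissible for all $\bar\Omega(t)$ with $t\le t'$. Every varifold-BV solution satisfies
\begin{align}
E_r[\mu_t,\chi(\cdot,t)|\bar\Omega(t)]&\le CE_0&&\text{for }0\le t\le t',\label{eq:gronwall}\\
\vartheta^2(x,t)&\le Ct^{-n/2}E_0&&\text{for }(x,t)\in Z,\ 0<t\le t',\label{eq:pointwise}
\end{align}
where $\vartheta(\cdot,t)$ is the weight associated with $\bar\Omega(t)$ and $C=C(t',r)$.
\end{proposition}

\subsection{Reduction to two phases}
The next three results deal with the features of the weak solution that the level set flow does not see: extra phases, hidden boundaries and multiplicity.

\begin{proposition}[Regularization]\label{prop:reg}
Assertion i) of Theorem~\ref{thm:general} holds.
\end{proposition}

\begin{lemma}[Level sets stay in their phase]\label{lem:avoid}
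Let $t_0\ge0$ and $a\in\R$. Suppose that $\{u(\cdot,t_0)=a\}$ is disjoint from $Z_{t_0}$ and lies in phase $i$. Then $\{u=a,\,t\ge t_0\}$ is disjoint from $Z$ and lies in phase $i$.
\end{lemma}

\begin{proposition}[No excess mass]\label{prop:mass}
Assume {\rm(R)}. Let $\mu$ be an integral Brakke flow with $\mu_0=\bar\mu_0$ and $\mu_t\ge\bar\mu_t$ for all $t$. Then $\mu_t=\bar\mu_t$ for all $t$, and $t\mapsto\bar\mu_t(\R^d)$ is continuous.
\end{proposition}

\subsection{Growth of the level set function}
Near a cylindrical singularity, neighboring level sets can be compared with time translates of $\cM$. The condition that we need is the following.
\begin{itemize}
\item[(M)] Each point of $\cS$ has a neighborhood in which $u$ has the sign of $a(x)-t$, or the sign of $t-a(x)$, for some continuous function $a$, and in which $\bar H\ne0$ on $\cR$.
\end{itemize}

\begin{proposition}[Linear growth]\label{prop:growth}
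If {\rm(M)} holds, then $|u|\ge c\min\{\dist(\cdot,\cM),1\}$. Moreover, for all small $\ell>0$ and all $X\in\cM\cap\{t\ge t_1\}$ there are points $X^\pm$ in $\{t\ge t_1\}$ with $|X^\pm-X|\le\ell$ and $\pm u(X^\pm)\ge c\ell$.
\end{proposition}

For the converse we use an upper bound for $u$ along chords. It holds without any assumption on the singularities.

\begin{lemma}[Chord estimate]\label{lem:chord}
There are $K,a_0>0$ such that for all $t\ge0$, $x,y\in\cM_t$ and $\lambda\in[0,1]$,
\[
\min\big\{|u(x+\lambda(y-x),t)|,\,a_0\big\}\le K\lambda|x-y|^2 .
\]
\end{lemma}

Linear growth and the chord estimate together say that $\cM$ is noncollapsed. This restricts its tangent flows.

\begin{proposition}[Noncollapsed tangent flows]\label{prop:tangent}
Let $t_*>t_1$, and let $(x_*,t_*)$ lie in the support of the outer flow. Suppose that for all $t\in(t_1,t_*)$ the outer flow equals $\bar\mu_t$ and
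\begin{equation}\label{eq:noncoll}
|\nu(x)\cdot(y-x)|\le C\big(1+|\bar H(x,t)|\big)|x-y|^2\qquad\text{for all }x,y\in\cR_t .
\end{equation}
Then, for negative times, every tangent flow at $(x_*,t_*)$ is a hyperplane, a sphere or a cylinder of multiplicity one.
\end{proposition}

\subsection{Decay near a round point}
Rescale a flow about a point $(x_*,t_*)$ by $y=e^{\tau/2}(x-x_*)$ and $\tau=-\log(t_*-t)$. If the rescaled hypersurface is the radial graph $|y|=\sqrt{2n}+v$ over $\Sph$, then
\begin{equation}\label{eq:rescaled}
\partial_\tau v=Lv+Q(v),\qquad L:=\Delta_{\Sph}+1 .
\end{equation}
Here $Q$ is a smooth function of the two-jet of $v$ that vanishes to second order at $0$. On spherical harmonics of degree $j$ the operator $L$ has the eigenvalue $1-j(j+n-1)/2n$. For $j=0,1,2$ this gives $1$, $\frac12$ and $-\frac1n$. Let $\Pi_+$, $\Pi_-$ and $\Pi_2$ be the projections onto the degrees $j\le1$, $j\ge2$ and $j=2$. We write $\|\cdot\|$ for the norm of $L^2(\Sph)$.

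\begin{lemma}[Contraction at the endpoint rate]\label{lem:contract}
There is $\eps_0>0$ with the following property. If $v$ and $\bar v$ solve \eqref{eq:rescaled} for $\tau\ge0$, with $C^4(\Sph)$ norms at most $\eps_0$ at all times, then $w:=v-\bar v$ satisfies
\[
\|\Pi_+w(0)\|\le\|\Pi_-w(0)\|,\qquad \|w(\tau)\|_{C^2}\le Ce^{-\tau/n}\|w(0)\|\quad\text{for }\tau\ge1 .
\]
\end{lemma}

\section{Proofs of the main theorems}

For small $|a|$, let $(\mu^a,\chi^a)$ be a varifold-BV solution starting from the smooth set $\{s_0>a\}$; it exists by \ref{A:exist}. By Lemma~\ref{lem:coerc}~iii) and Lemma~\ref{lem:avoid} with $t_0=0$, it satisfies
\begin{equation}\label{eq:parallel}
E_0\le Ca^2,\qquad \chi^a_1=1\text{ on }\{u>a\},\qquad\chi^a_P=1\text{ on }\{u<a\}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:general}}
Assertion i) is Proposition~\ref{prop:reg}.

\emph{Step 1: Proof of ii).} Let $s$ be the signed distance of $\bar\Omega(t_1)$. By \eqref{eq:pointwise}, $Z_{t_1}\subset\{|s|\le\eps\}$ with $\eps=C\sqrt{E_0}$. On each component of $\{|s|>\eps\}$ the function $\chi(\cdot,t_1)$ is constant. Each such component contains one of the finitely many components of $\{|s|>r/4\}$. For small $\delta$, the bulk term in \eqref{eq:gronwall} therefore forces $\chi(\cdot,t_1)=\bar\chi(\cdot,t_1)$ on $\{|s|>\eps\}$. The function $u(\cdot,t_1)$ is $1$-Lipschitz and has the sign of $s$, so $|u(\cdot,t_1)|\le|s|$. Hence Lemma~\ref{lem:avoid} applies at time $t_1$ to every level $a$ with $|a|>\eps$, and ii) follows.

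\emph{Step 2: Proof of iii).} We have $|\chi_i-\bar\chi_i|\le2|\psi-\bar\psi|$. By ii), \eqref{eq:gronwall} and Lemma~\ref{lem:coerc}~ii),
\[
\sup_{t\ge0}\|\chi(\cdot,t)-\bar\chi(\cdot,t)\|_{L^1}\le C\sqrt{E_0}+C\sup_{t\ge0}\big|\{|u(\cdot,t)|\le C\sqrt{E_0}\}\big| .
\]
The set $\{|u|\le1\}$ is compact. If $t_k\to t$ and $\eps_k\to0$, then the sets $\{|u(\cdot,t_k)|\le\eps_k\}$ eventually lie in any given neighborhood of $\cM_t$. So the right-hand side tends to zero if $\cM$ does not fatten. If instead $|\cM_t|>0$ for some $t$, then by \eqref{eq:parallel} the solutions $\chi^{a}$ and $\chi^{-a}$ differ on all of $\cM_t$, however small $a>0$ is.

\emph{Step 3: Proof of iv).} Condition (R) excludes fattening. Let $(\mu^k,\chi^k)$ be solutions with $E_0\to0$, and let $\mu$ be a subsequential limit as in \ref{A:comp}. By Lemma~\ref{lem:coerc}~ii), $\mu_0=\bar\mu_0$. By iii) and the lower semicontinuity of perimeter, $\mu_t\ge|\nabla\bar\chi_1(\cdot,t)|\ge\bar\mu_t$ for all $t$. Proposition~\ref{prop:mass} gives $\mu=\bar\mu$, so the whole sequence converges.

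The total masses converge for $t\le t_1$ by \eqref{eq:gronwall} and Lemma~\ref{lem:coerc}~ii). They converge for $t\ge t_1$ because ii) confines the supports to a compact subset of space-time. They are monotone in $t$ and their limit is continuous, so the convergence is uniform. Smooth convergence follows from \ref{A:reg} and iii). Uniqueness follows by taking a constant sequence, and existence from \ref{A:exist}.

Finally, for $d=2$ the set $\cS$ is finite by \cite{GH,Gra}. For $d=3$ the last sentence of the theorem follows from \ref{A:BK}. \qed

\subsection{Proof of Theorem~\ref{thm:linear}}\label{sec:prooflinear}

\emph{Step 1: {\rm(R)} and {\rm(M)} imply \eqref{eq:linear}--\eqref{eq:after}.} Estimate \eqref{eq:linear} follows from Theorem~\ref{thm:general}~ii) and Proposition~\ref{prop:growth}. Take $\ell$ in Proposition~\ref{prop:growth} to be a large multiple of $\sqrt{E_0}$, or any small number if $E_0=0$. Then $X^+$ and $X^-$ lie in different phases, so the segment between them meets $Z$. This gives \eqref{eq:reverse}.

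By Theorem~\ref{thm:general}~iv), near $\mathcal K$ the solution is classical and is the normal graph of a function $h$ that is small in $C^3$. We may apply \eqref{eq:linear} with a smaller $t_1$, and it then gives $|h|\le C\sqrt{E_0}$ near $\mathcal K$. Both $h$ and $0$ solve the equation for normal graphs over $\cR$. So $h$ solves a homogeneous linear uniformly parabolic equation, whose coefficients have locally bounded derivatives of all orders by interior regularity. Schauder estimates yield \eqref{eq:graph}.

If $\cS_t=\emptyset$ and $t>0$, take $\mathcal K=\cM_t\times\{t\}$. By Theorem~\ref{thm:general}~ii) the graph is all of $Z_t$, and the phases away from it are the correct ones. Lemma~\ref{lem:coerc}~iii) gives \eqref{eq:after}. For $t=0$, use Lemma~\ref{lem:coerc}~iv).

\emph{Step 2: {\rm(a)} implies {\rm(R)} and {\rm(M)}.} Let $t_*\in(t_1,\infty]$ be the first time at which the outer flow has a non-cylindrical singular point. By \ref{A:outer}, in $\{t<t_*\}$ the set $\cM$ is the support of the outer flow, and $u$ takes both signs in every neighborhood of every point of $\cM$.

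Near a smooth point of the outer flow, $\cM$ divides space-time into two connected pieces. The same is true near a cylindrical point, where $\cM=\{t=a(x)\}$. In both cases $u$ must have opposite signs on the two pieces. So in $\{t<t_*\}$ the smooth points form $\cR$, and (M) holds at the cylindrical points. The latter have parabolic Hausdorff dimension at most $n-1$. In particular, the outer flow equals $\bar\mu_t$ for $t<t_*$. If (a) holds, then $t_*=\infty$, and we obtain (R) and (M).

\emph{Step 3: {\rm(b)} implies \eqref{eq:noncoll}.} By (b) and \eqref{eq:parallel} there is a constant $C_0$ with the following property for all small $|a|$. Every path in $\{t\ge t_1\}$ from $\{u<a\}$ to $\{u>a\}$ contains a point within distance $C_0|a|$ of $\cM$. Indeed, such a path must meet the support of $\mu^a$.

Let $X_0=(x,t)\in\cR$ with $t>t_1$. Let $X$ be close to $X_0$ with $u(X)>0$, and put $a:=2u(X)$. Move from $X$ away from $\cM$ along the space-time normal of $\cR$, until the distance to $\cM$ reaches a small number depending only on $X_0$. If $X$ is close enough to $X_0$, then $u>a$ at the endpoint. The distance to $\cM$ increases along the path, so $\dist(X,\cM)\le C_0a$. Arguing in the same way where $u<0$, we obtain
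\begin{equation}\label{eq:localgrowth}
\dist(X,\cM)\le2C_0|u(X)|\qquad\text{for all $X$ close to $X_0$}.
\end{equation}
The neighborhood depends on $X_0$, but $C_0$ does not.

Now let $y\in\cM_t$ and $X_\lambda:=(x+\lambda(y-x),t)$. The space-time unit normal of $\cR$ is $(\nu,-\bar H\cdot\nu)/\sqrt{1+|\bar H|^2}$, so
\[
\dist(X_\lambda,\cM)=\lambda\,\frac{|\nu(x)\cdot(y-x)|}{\sqrt{1+|\bar H(x,t)|^2}}+O(\lambda^2)\qquad\text{as }\lambda\downarrow0 .
\]
By \eqref{eq:localgrowth} and Lemma~\ref{lem:chord}, the left-hand side is at most $2C_0K\lambda|x-y|^2$ for small $\lambda$. Dividing by $\lambda$ and letting $\lambda\downarrow0$ gives \eqref{eq:noncoll} for all $t>t_1$.

\emph{Step 4: {\rm(b)} implies {\rm(a)}.} Suppose that $t_*<\infty$, and let $(x_*,t_*)$ be a non-cylindrical singular point. By Steps 2 and 3, Proposition~\ref{prop:tangent} applies. So the tangent flows at this point are hyperplanes of multiplicity one. Since the outer flow is unit-regular, the point is smooth, a contradiction. \qed

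\subsection{Proof of Theorem~\ref{thm:round}}
We may assume $\bar x=0$. The set $\cS$ is a single point, and $\bar\Omega(t)$ is strictly convex for $t$ near $T_{ext}$. So (R) and (M) hold, and Step 1 of Section~\ref{sec:prooflinear} gives \eqref{eq:linear}--\eqref{eq:graph}.

Let $\bar v$ describe the reference flow, rescaled about $(0,T_{ext})$. Fix $\eps_0$ as in Lemma~\ref{lem:contract}, small in terms of $d$ only. A parabolic rescaling shifts $\tau$, so we may assume that $T_{ext}>2$ and that $\|\bar v(\tau)\|_{C^4}\le\eps_0/2$ for all $\tau\ge0$. Take $t_1:=T_{ext}-\frac14$.

\emph{Step 1: Extinction.} By Theorem~\ref{thm:general}~i) and \eqref{eq:graph}, the solution is classical on $(CE_0^{2/n},t_1]$, and $\Omega(t):=\{\chi_1(\cdot,t)=1\}$ is strictly convex for $t\in[T_{ext}-1,t_1]$. By \cite{GH,Hui84}, the classical flow from $\Omega(t_1)$ shrinks to a round point $z_*$ at some time $t_\chi$. Apply \eqref{eq:gronwall} with this flow as the reference and with zero initial error. It shows that the weak solution coincides with this flow on $[t_1,t_\chi)$. Since mass is nonincreasing, $\mu_t=0$ for $t\ge t_\chi$. By \eqref{eq:linear} and \eqref{eq:reverse}, $|t_\chi-T_{ext}|\le C\sqrt{E_0}$, and $z_*\to0$ as $E_0\to0$.

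\emph{Step 2: Uniform closeness to the sphere.} Let $v$ describe the solution, rescaled about $(z_*,t_\chi)$. We claim that $\|v(\tau)\|_{C^4}\le\eps_0$ for all $\tau\ge0$ if $E_0$ is small.

Otherwise there are solutions $v_k$ with $E_0\to0$ and first times $\tau_k$ at which the norm reaches $\eps_0$. Since $v_k\to\bar v$ smoothly on bounded intervals, $\tau_k\to\infty$. Let $F(v)$ be the Gaussian area of the graph of $v$. By \ref{A:mono}, $F(v_k(\tau))$ decreases to $F(0)$ as $\tau\to\infty$. Hence, for each fixed $\tau$,
\[
\limsup_{k\to\infty}F(v_k(\tau_k-1))\le F(\bar v(\tau)),
\]
and the right-hand side tends to $F(0)$ as $\tau\to\infty$. So the decrease of $F(v_k)$ on $[\tau_k-1,\tau_k]$ tends to zero. By interior estimates, a subsequence of $v_k(\tau_k+\cdot)$ converges smoothly on $[-\frac12,0]$. The limit is a stationary solution of \eqref{eq:rescaled} with $C^4$ norm $\eps_0$. But Lemma~\ref{lem:contract}, applied to this solution and to $0$, shows that it vanishes. This proves the claim.

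\emph{Step 3: The shift.} Let $w:=v-\bar v$. The graph of $v(0)$ is $\partial\Omega(t_\chi-1)-z_*$. By \eqref{eq:graph} and Step 1, $\partial\Omega(t_\chi-1)$ is $C\sqrt{E_0}$-close in $C^2$ to $\partial\bar\Omega(T_{ext}-1)$, which is the graph of $\bar v(0)$. Translating a radial graph with outer normal $\nu$ in the direction $-z_*$ changes its radial function at the rate $-z_*\cdot\nu/(\theta\cdot\nu)$, where $\theta=y/|y|$. Therefore
\[
\big|w(0)+z_*\cdot\theta\big|\le C\sqrt{E_0}+C_d(\eps_0+|z_*|)|z_*|,
\]
with $C_d$ depending only on $d$. The function $z_*\cdot\theta$ lies in the range of $\Pi_+$. So the inequality $\|\Pi_+w(0)\|\le\|\Pi_-w(0)\|$ gives
\[
|z_*|\le C\sqrt{E_0}+C_d(\eps_0+|z_*|)|z_*| .
\]
Absorbing the last term proves \eqref{eq:shifts}. It also gives $\|w(0)\|\le C\sqrt{E_0}$.

\emph{Step 4: Decay.} For $\tau\ge1$ we have $z(t)=z_*$ and $T_{ext}-T(t)=t_\chi-t=e^{-\tau}$. After rescaling about $(z_*,t_\chi)$, the sets $\Omega(t)$ and $z(t)+\bar\Omega(T(t))$ are bounded by the graphs of $v(\tau)$ and $\bar v(\tau)$. By Lemma~\ref{lem:contract} and Lemma~\ref{lem:coerc}~iii), the left-hand side of \eqref{eq:decay} is at most
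\[
Ce^{-n\tau/2}\|w(\tau)\|_{C^1}^2\le CE_0\,(e^{-\tau/2})^{n+4/n}.
\]
This is \eqref{eq:decay}, because $r_T=\kappa e^{-\tau/2}$. For $t\le T_{ext}/4$ there is no shift, and \eqref{eq:decay} follows from \eqref{eq:gronwall}. At the remaining times, which lie in $[T_{ext}/4,t_1]$, it follows from \eqref{eq:graph}, \eqref{eq:shifts} and Lemma~\ref{lem:coerc}~iii).

\emph{Step 5: Optimality.} We now drop the normalization of time and let $\partial\Omega_0=\Sph$, so that $\bar v=0$. Consider the classical flow from the graph of $\eps\varphi$, where $\varphi\neq0$ is a spherical harmonic of degree two and $\eps$ is small. Then $E_0\le C\eps^2$. Let $\tau_0:=-\log t_\chi$.

To first order, the translation and the dilation that enter $v(\tau_0)$ affect only the degrees $j\le1$. So $\Pi_2v(\tau_0)=\eps\varphi+O(\eps^2)$ by \eqref{eq:shifts}. By the steps above and smooth dependence on the data, $\|v(\tau)\|_{C^2}\le C\eps e^{-\tau/n}$ for all $\tau\ge\tau_0$. Hence
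\[
\frac d{d\tau}\big(e^{\tau/n}\Pi_2v\big)=e^{\tau/n}\Pi_2Q(v)=O(\eps^2e^{-\tau/n}),
\]
and consequently $\|\Pi_2v(\tau)\|\ge c\eps e^{-\tau/n}$ for all $\tau\ge\tau_0$.

Let $B$ be any ball of radius $\varrho$, and let $t<t_\chi$. Put $e:=\varrho^{-n}E_\varrho[\mu_t,\chi(\cdot,t)|B]$. If \eqref{eq:decay} held with an exponent larger than $\alpha_d$, then the shifted balls would satisfy $e=o(\varrho^{4/n})$ as $\varrho\to0$. By Lemma~\ref{lem:coerc}~ii), $|\Omega(t)\triangle B|=o(\varrho^d)$. So $t\uparrow t_\chi$ and $\varrho\simeq e^{-\tau/2}$, and the rescaled sphere $\partial B$ is the graph of a small function $v'$. Since $\partial B$ is a sphere, $\|\Pi_2v'\|\le C\|v'\|^2$. Thus
\[
c\eps e^{-\tau/n}\le\|v-v'\|+C\|v'\|^2\le C\|v-v'\|+Ce^{-2\tau/n}.
\]
Lemma~\ref{lem:coerc}~iii) now gives $e\ge c\|v-v'\|^2\ge c\eps^2\varrho^{4/n}$ for large $\tau$, a contradiction. \qed

\section{Weak-strong stability estimates}\label{sec:ws}

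\subsection{Proof of Lemma~\ref{lem:coerc}: Coercivity}
We have
\begin{equation}\label{eq:minor}
|\nabla\psi|\le\tfrac12\big(|\nabla\chi_1|+|\nabla\chi_P|\big)\le\mu-\tfrac12\sum_{1<i<P}|\nabla\chi_i| ,
\end{equation}
so $|m|\le1$. Assertion i) follows from $1-|\xi|^2\simeq\vartheta^2$ and the identity
\[
2(1-\xi\cdot m)=(1-|\xi|^2)+(1-|m|^2)+|m-\xi|^2 .
\]
For ii), split $\R^d$ along $|s|=\lambda$. This gives $\|\psi-\bar\psi\|_{L^1}\le C\lambda+CE/\lambda$ for $\lambda\le\frac14$, and we take $\lambda=\sqrt E/4$. Integration by parts gives
\[
\int\phi\,d\mu-\int_{\partial A}\phi\,d\cH^n=\int\phi\,(1-\xi\cdot m)\,d\mu-\int(\psi-\bar\psi)\nabla\cdot(\phi\xi)\,dx,
\]
which completes ii). For iii), the bulk term is comparable to $\|h\|_{L^2}^2$ in tubular coordinates, and $1-\xi\cdot m\le C(h^2+|\nabla h|^2)$ on the graph.

For iv), let $\tilde\xi$ be defined with another scale, or with a cutoff that equals one near $0$, as in \cite{FHMM}. Then $\xi=\tilde\xi$ on $\partial A$ and $|\nabla\cdot(\xi-\tilde\xi)|\le C|\vartheta|$. Hence
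\[
\int(\xi-\tilde\xi)\cdot m\,d\mu=-\int(\psi-\bar\psi)\nabla\cdot(\xi-\tilde\xi)\,dx
\]
is controlled by the bulk term, and the interface terms are nonnegative for both fields. This proves the first claim. Up to a comparable weight in place of $|\vartheta|$, the functional of \cite{FHMM} is
\[
\tilde E=\int(1-\tilde\xi\cdot m)\,d\mu+\int|\chi_1-\one_A||\vartheta|\,dx+\sum_{1<i<P}\int\chi_i\,dx .
\]
The quantities $|\psi-\bar\psi|$ and $|\chi_1-\one_A|+\sum_{1<i<P}\chi_i$ are comparable pointwise. The union of the phases $1<i<P$ has finite volume if $E<\infty$, and it has perimeter at most $2E$ by \eqref{eq:minor}. By the isoperimetric inequality its volume is at most $CE^{d/n}$. The second claim follows. \qed

\subsection{Proof of Proposition~\ref{prop:gronwall}: Smooth time intervals}
The first estimate is a special case of the relative energy inequality of \cite{FHLS}. We include a short proof. Assume $E_0<\infty$.

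\emph{Step 1: The interface term.} Let $s$, $\xi$, $\vartheta$ be associated with $\bar\Omega(t)$, and let $B:=-(\partial_ts)\xi$. We have $\partial_ts=\Delta s$ on $\{s=0\}$, and $\partial_ts+B\cdot\nabla s=O(s^2)$ near this set, together with $O(|s|)$ for the gradient of this expression. It follows that
\begin{equation}\label{eq:calib}
\begin{gathered}
\big|\partial_t\xi+(B\cdot\nabla)\xi+(\nabla B)^{\mathsf T}\xi\big|+\big|B+(\nabla\cdot\xi)\xi\big|+\big|\partial_t\vartheta+\nabla\cdot(\vartheta B)\big|\le C|\vartheta|,\\
\big|\xi\cdot(\partial_t\xi+(B\cdot\nabla)\xi)\big|\le C\vartheta^2 .
\end{gathered}
\end{equation}
All time derivatives below are understood in integrated form. The energy inequality and the equation $\partial_t\psi=-(H\cdot m)\mu_t$ give
\[
\frac d{dt}\int(1-\xi\cdot m)\,d\mu_t\le\int\big(-|H|^2-(\nabla\cdot\xi)H\cdot m-\partial_t\xi\cdot m\big)\,d\mu_t .
\]
We add the two identities
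\begin{align*}
0&=\int\big(H\cdot B+\nabla\cdot B-\nu\cdot(\nu\cdot\nabla)B\big)\,d\mu_t,\\
0&=\int m\cdot\big((\nabla\cdot\xi)B+(\xi\cdot\nabla)B-(\nabla\cdot B)\xi-(B\cdot\nabla)\xi\big)\,d\mu_t .
\end{align*}
The first is the definition of $H$. The second holds because the field in brackets is divergence free. The resulting integrand is $I_1+I_2$, where
\begin{align*}
I_1&:=-(H-B)\cdot\big(H+(\nabla\cdot\xi)m\big),\\
I_2&:=(\nabla\cdot B)(1-\xi\cdot m)-\nu\cdot(\nu\cdot\nabla)B+m\cdot(\xi\cdot\nabla)B-m\cdot\big(\partial_t\xi+(B\cdot\nabla)\xi\big).
\end{align*}
By Young's inequality, \eqref{eq:calib} and Lemma~\ref{lem:coerc}~i),
\[
I_1\le-\tfrac12|H-B|^2+\tfrac12|B+(\nabla\cdot\xi)m|^2\le-\tfrac12|H-B|^2+C(1-\xi\cdot m).
\]
Rectifiable sets have the same tangent planes almost everywhere on their intersection, so $m$ is parallel to $\nu$. Hence $\nu\otimes\nu=m\otimes m+O(1-|m|^2)$. Up to an error $O(1-\xi\cdot m)$, the term $I_2$ therefore equals
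\[
-(m-\xi)\cdot\big(\partial_t\xi+(B\cdot\nabla)\xi+(\nabla B)^{\mathsf T}\xi\big)-\xi\cdot\big(\partial_t\xi+(B\cdot\nabla)\xi\big).
\]
This is $O(1-\xi\cdot m)$ as well, by \eqref{eq:calib} and Lemma~\ref{lem:coerc}~i).

\emph{Step 2: The bulk term.} We have $|\psi-\bar\psi||\vartheta|=(\bar\psi-\psi)\vartheta$, and $\vartheta=0$ on $\partial\bar\Omega(t)$. Therefore
\[
\frac d{dt}\int(\bar\psi-\psi)\vartheta\,dx=\int(\bar\psi-\psi)\big(\partial_t\vartheta+\nabla\cdot(\vartheta B)\big)\,dx+\int\vartheta\,(H-B)\cdot m\,d\mu_t .
\]
By \eqref{eq:calib}, the right-hand side is at most $CE_r+\frac r2\int|H-B|^2\,d\mu_t$. Dividing by $r$ and adding Step 1 gives $\frac d{dt}E_r\le CE_r$. This proves \eqref{eq:gronwall}.

\emph{Step 3: The pointwise bound.} Let $\nu$ be any unit vector, and put $\sigma^2:=1-(\nu\cdot\nabla s)^2$. Since $\nabla^2s\,\nabla s=0$, we have $|\nabla^2s(\nu,\nu)|\le C\sigma^2$. Also $|\partial_ts-\Delta s|\le C|s|$. Where $|s|$ is small, it follows that
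\[
(\partial_t-\Delta_\nu)s^2\le Cs^2+C|s|\sigma^2-2\sigma^2\le Cs^2 .
\]
Elsewhere $\vartheta^2$ is bounded below and has bounded derivatives. So $(\partial_t-\Delta_\nu)(e^{-\lambda t}\vartheta^2)\le0$ on $\R^d\times[0,t']$ for some $\lambda$. By \ref{A:mono}, every $(x,t)\in Z$ with $0<t\le t'$ satisfies
\[
\vartheta^2(x,t)\le e^{\lambda t}(4\pi t)^{-n/2}\int\vartheta^2\,d\mu_0 .
\]
Lemma~\ref{lem:coerc}~i) gives \eqref{eq:pointwise}. \qed

\subsection{Proof of Proposition~\ref{prop:reg}: Regularization}
It suffices to show that the solution is classical near each $(x,t)\in Z$ with $CE_0^{2/n}<t\le t_1$. Indeed, $\chi_i(\cdot,t)$ is then locally constant on $\R^d$ for $1<i<P$, and so it vanishes by \eqref{eq:gronwall}.

Suppose that this fails. Then there are solutions with errors $E_0^k\to0$ and non-classical points $(x_k,t_k)\in Z^k$ with $0<t_k\le t_1$ and $E_0^kt_k^{-n/2}\to0$. We may assume that $t_k\to t_\infty$.

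If $t_\infty>0$, apply Proposition~\ref{prop:gronwall} with some $t'>t_1$. By Lemma~\ref{lem:coerc}~ii), the solutions converge to $(\bar\mu,\bar\chi)$ on $[0,t']$. By \eqref{eq:pointwise}, the points $x_k$ accumulate on $\cM_{t_\infty}$. This contradicts \ref{A:reg}.

If $t_\infty=0$, rescale parabolically about $(x_k,0)$ by the factor $t_k^{-1/2}$, and keep the notation. Along a subsequence, the rescaled initial fields $\xi^k$ converge in $C^1_{loc}$ to a constant vector $e$ with $|e|\le1$. The nonnegative measures $\mu_0^k-\xi^k\cdot\nabla\psi^k(\cdot,0)$ have total mass at most $E_0^kt_k^{-n/2}\to0$. Testing with a cutoff and integrating by parts gives $\mu_0^k(B_R)\le CR^d$ for $R\ge1$. So \ref{A:comp} provides a limit $(\mu,\chi)$ whose support contains $(0,1)$. In particular $\mu_0\ne0$. At time zero,
\[
\tfrac12\sum_{i=1}^P|\nabla\chi_i|\le\mu_0=e\cdot\nabla\psi\le\tfrac12|e|\big(|\nabla\chi_1|+|\nabla\chi_P|\big).
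\]
Hence $|e|=1$, the phases $1<i<P$ are empty, and $\nabla\chi_1=e|\nabla\chi_1|$. So phase $1$ is a half-space, phase $P$ is its complement, and $\mu_0=\cH^n\llcorner\Gamma$ for the hyperplane $\Gamma$ between them.

By avoidance of large balls, the flow $\mu$ stays in $\Gamma$. The phases are locally constant off $\Gamma$ and continuous in time, so they do not change. It follows that $\mu_t\ge\cH^n\llcorner\Gamma$ for all $t$. For $X\in\Gamma\times(t,\infty)$, monotonicity gives $\int\rho_X\,d\mu_t\le\int\rho_X\,d\mu_0=1$, and $\Gamma$ alone contributes $1$. Thus $\mu_t=\cH^n\llcorner\Gamma$ for all $t$. By \ref{A:reg}, the rescaled solutions are eventually classical near $(0,1)$, a contradiction. \qed

\subsection{Proof of Lemma~\ref{lem:avoid}: Level sets stay in their phase}
By \ref{A:level}, the compact set $\mathcal K:=\{u=a,\,t\ge t_0\}$ is disjoint from $Z$. So $\chi_i$ is locally constant near $\mathcal K$, and $\mathcal K\cap\{\chi_i=0\}$ is compact. If this set is nonempty, let $(x',t')$ be an earliest point of it. Then $t'>t_0$, and some neighborhood of $(x',t')$ contains no point of $\mathcal K$ with $t<t'$. Avoidance of a small shrinking ball gives $(x',t')\notin\mathcal K$, a contradiction. \qed

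\subsection{Proof of Proposition~\ref{prop:mass}: No excess mass}
We compare the energy inequality for $\mu$ with an energy equality for $\bar\mu$. For mean convex flows, the absence of mass drop is due to Metzger and Schulze \cite{MS}.

By \ref{A:level}, $\supp\mu_t\subset\cM_t$. Test the first variation of $\mu_t$ with fields that are normal to $\cR_t$ and supported away from $\cS_t$. This shows that $H\cdot\nu=\bar H\cdot\nu$ holds $\mu_t$-a.e.\ on $\cR_t$, for a.e.\ $t$. Since $\mu_t\ge\bar\mu_t$, we obtain
\begin{equation}\label{eq:upper}
\bar\mu_t(\R^d)\le\mu_t(\R^d)\le\bar\mu_0(\R^d)-\int_0^t\!\!\int|\bar H|^2\,d\bar\mu_{t'}\,dt' .
\end{equation}
Since $\partial\Omega_0$ is smooth, \ref{A:mono} also gives $\bar\mu_t(B_\varrho(x))\le C\varrho^n$ for all $x$, $t$ and $\varrho$.

Given $\eps>0$, cover $\cS$ by finitely many parabolic cylinders of radii $\varrho_j$ with $\sum_j\varrho_j^n<\eps$. Let $\phi_j$ be a smooth function with values in $[0,1]$ that vanishes on the $j$-th cylinder, equals one outside the doubled cylinder, and satisfies $|\nabla\phi_j|^2+|\partial_t\phi_j|\le C\varrho_j^{-2}$. Put $\phi:=\min_j\phi_j$. On the support of $\phi$ the flow $\cM$ is smooth, so
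\[
\int\phi\,d\bar\mu_t-\int\phi\,d\bar\mu_0=\int_0^t\!\!\int\big(D_t\phi-\phi|\bar H|^2\big)\,d\bar\mu_{t'}\,dt',
\]
where $D_t$ is the derivative along the normal motion. Almost everywhere,
\[
|D_t\phi|\le\sum_j|\partial_t\phi_j|+|\bar H|\Big(\sum_j|\nabla\phi_j|^2\Big)^{1/2}.
\]
The $j$-th doubled cylinder has $\bar\mu_t\,dt$-measure at most $C\varrho_j^{n+2}$, and $\bar H$ is square integrable by \eqref{eq:upper}. So the integral of $|D_t\phi|$ is at most $C(\eps+\sqrt\eps)$. For small $\eps$ we have $\phi=1$ at time zero. Letting $\eps\to0$ shows that $\bar\mu_t(\R^d)$ is at least the right-hand side of \eqref{eq:upper}. Hence equality holds throughout \eqref{eq:upper}, which proves both claims. \qed

\section{Estimates for the level set function}

\subsection{Proof of Proposition~\ref{prop:growth}: Linear growth}
Following \cite{HW}, we glue the arrival time near $\cS$ to the distance function near $\cR$. Define the signed distances to $\cM$ in time and in space,
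\[
g(x,t):=\sgn u(x,t)\,\inf\{|t-t'|:(x,t')\in\cM\},\qquad s(x,t):=\sgn u(x,t)\,\dist(x,\cM_t).
\]

\emph{Step 1: The function $g$ near $\cS$.} By (M), there is an open set $U$ with $\cS\subset U\subset\{t>t_1\}$ in which $g$ is locally of the form $\pm(a(x)-t)$, and in which $\bar H\ne0$ on $\cR$. The last property implies that $g$ is smooth with $\nabla g\neq0$ near $\cR\cap U$.

We claim that $g$ is a viscosity solution of $\cL g=0$ in $U$. The indicator function of $\{u\ge0\}$ is a subsolution, because it is the decreasing limit of the solutions $\min\{1,(1+ku)_+\}$. Suppose that $\phi$ touches $g$ from above at $X$, and let $c:=g(X)$. Then $\phi-c+1$ touches the indicator function of $\{g\ge c\}$ from above at $X$. Near $X$ this set is a time translate of $\{u\ge0\}$. So $\phi$ satisfies the subsolution inequality at $X$. The same argument applies to $-g$ and $-u$, and the claim follows.

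\emph{Step 2: Gluing.} Choose $\omega\in C_c^\infty(U;[0,1])$ with $\omega=1$ near $\cS$, and put $w:=\omega g+(1-\omega)s$. Near $\cM$, the function $w$ is continuous, has the sign of $u$, and satisfies $|w|\ge\dist(\cdot,\cM)$.

Near a point of $\cS$ we have $w=g$. Near a point of $\cR$, the function $w$ is smooth. Its gradient on $\cR$ is a convex combination of two positive multiples of the inner normal, so it does not vanish. The zero set of $w$ moves by mean curvature, so $\cL w=0$ on $\cR$. Hence $|\cL w|\le C|w|$ near each point of $\cR$. By compactness there are $\lambda>0$ and a compact neighborhood $N$ of $\cM$ in $\R^d\times[0,\infty)$ such that $-\lambda|w|\le\cL w\le\lambda|w|$ in $N$, in the viscosity sense.

\emph{Step 3: Comparison.} The operator $\cL$ is homogeneous of degree one. So $f:=\beta e^{-\lambda t}w$ is a subsolution in $N\cap\{u>0\}$ for every $\beta>0$. Choose $\beta\le1$ so small that $|f|\le|u|$ on the relative boundary of $N$. Define $\tilde u:=\max\{u,f\}$ on $N\cap\{u>0\}$ and $\tilde u:=u$ elsewhere.

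The function $\tilde u$ is continuous. It is a subsolution, because a function that touches it from above also touches either $u$ or $f$ from above. It equals $u$ outside a compact set, and also at $t=0$, where $w=s_0$. The comparison principle gives $\tilde u\le u$. The same argument applies to $-u$ and $-w$. Therefore $|u|\ge c|w|\ge c\dist(\cdot,\cM)$ on $N$. Outside $N$ we have $|u|\ge c$.

For the last assertion, move from $X$ by $\pm\ell$ in time if $X$ is close to $\cS$. Otherwise move by $\pm\ell$ along the spatial normal. In both cases $w$ changes by at least $c\ell$, with opposite signs for the two directions. \qed

\subsection{Proof of Lemma~\ref{lem:chord}: Chord estimate}
Let $\beta$ be smooth and nondecreasing, equal to the identity on $[-a_0,a_0]$, and constant on each side of $[-2a_0,2a_0]$. Choose $a_0$ so small that $\beta(s_0)$ is smooth. The solution $\beta(u)$ is constant outside a fixed ball for all times. So we may restrict it to a large cube and extend it periodically, and the extension is again a solution. Let $u^\eps$ be the smooth periodic solutions of
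\[
\partial_tu^\eps=W\,\nabla\cdot\frac{\nabla u^\eps}W,\qquad W:=\sqrt{\eps^2+|\nabla u^\eps|^2},
\]
with the same initial data. As in \cite[Section~4]{ES}, they converge locally uniformly to the extension of $\beta(u)$.

The graphs of $u^\eps/\eps$ move by mean curvature in $\R^{d+1}$. Their unit normal is $\nu=(-\nabla u^\eps,\eps)/W$. The last component of $\nu$ solves the linearized flow equation, and hence so does $\Phi:=K/W$, where $K:=\|\nabla^2\beta(s_0)\|_{L^\infty}$. For the points $X,Y$ of the graph above $x,y$, the inequality $2|(Y-X)\cdot\nu(X)|\le\Phi(X)|Y-X|^2$ reads
\begin{equation}\label{eq:twopoint}
\big|u^\eps(y)-u^\eps(x)-\nabla u^\eps(x)\cdot(y-x)\big|\le\frac K2\Big(|x-y|^2+\frac{|u^\eps(x)-u^\eps(y)|^2}{\eps^2}\Big).
\end{equation}
At $t=0$ this holds for all $x,y$ by Taylor's theorem. By \ref{A:andrews} it holds at all times.

Fix $t$, $x$ and $y$, and put $f(\lambda):=u^\eps(x+\lambda(y-x),t)$ for $\lambda\in[0,1]$. If $f(\lambda')=f(\lambda)$ for some $\lambda'\ne\lambda$, then \eqref{eq:twopoint} gives $|f'(\lambda)|\le\frac K2|x-y|^2$. Let $M:=\max\{|f(0)|,|f(1)|\}$. If $|f(\lambda)|>M$ and $f'(\lambda)\ne0$, then such a $\lambda'$ exists by the intermediate value theorem. So $(|f|-M)_+$ is Lipschitz with constant $\frac K2|x-y|^2$, and it vanishes at $0$. Therefore
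\[
|f(\lambda)|\le M+\tfrac K2\lambda|x-y|^2 .
\]
If $x,y\in\cM_t$, then $M\to0$ as $\eps\to0$. The lemma follows because $|\beta(u)|\ge\min\{|u|,a_0\}$. \qed

\subsection{Proof of Proposition~\ref{prop:tangent}: Noncollapsed tangent flows}
Consider rescalings about $(x_*,t_*)$, at scales $\lambda_k\to0$, that converge to a tangent flow. We use the monotonicity formula, pass to a subsequence, and multiply the scales by a fixed factor if necessary. We may then assume that the rescaled regular slices $R_k$ at time $-1$ satisfy
\[
\int_{R_k\cap B_R}\big|H+\tfrac12x^\perp\big|^2\,d\cH^n\to0\qquad\text{for every }R .
\]
Moreover $\cH^n\llcorner R_k\rightharpoonup\mu_\infty$, where $\mu_\infty$ is the slice of the tangent flow at time $-1$. It is the weight of an integral varifold with $H=-\frac12x^\perp$. Let $\Sigma:=\supp\mu_\infty$.

Choose $\eps_k\to0$ so slowly that the sets $G_k:=\{x\in R_k:|H+\frac12x^\perp|\le\eps_k\}$ satisfy $\cH^n\llcorner G_k\rightharpoonup\mu_\infty$. After rescaling, \eqref{eq:noncoll} gives
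\begin{equation}\label{eq:ncscaled}
|\nu(x)\cdot(y-x)|\le C\big(\lambda_k+\eps_k+|x\cdot\nu(x)|\big)|x-y|^2\qquad\text{for }x\in G_k,\ y\in R_k .
\end{equation}
Every point of $\Sigma$ is a limit of points of $G_k$. So for each $x\in\Sigma$ there is a unit vector $\nu_x$ with
\begin{equation}\label{eq:nclimit}
|\nu_x\cdot(y-x)|\le C\,|x\cdot\nu_x|\,|x-y|^2\qquad\text{for all }y\in\Sigma .
\end{equation}

\emph{Step 1: Multiplicity one.} Fix $x\in\Sigma$, and put $\Lambda:=C(|x|+2)$. For small $\varrho$ let
\[
U:=B_\varrho(x)\cap\{y:|\nu_x\cdot(y-x)|<\Lambda\varrho^2\}.
\]
By \eqref{eq:nclimit}, $\mu_\infty(B_\varrho(x))=\mu_\infty(U)\le\liminf_k\cH^n(G_k\cap U)$.

Let $k$ be large and $x'\in G_k\cap U$. By \eqref{eq:ncscaled}, the two open balls of radius $1/2\Lambda$ that are tangent to $R_k$ at $x'$ do not meet $R_k$. Let $\ell<1/2\Lambda$. The map $(x',h)\mapsto x'+h\nu(x')$ is then injective on $(G_k\cap U)\times(-\ell,\ell)$, and its Jacobian is at least $(1-2\Lambda\ell)^n$. Its image lies in a cylinder of radius $\varrho+\ell$ and height $2(\ell+\Lambda\varrho^2)$. With $\omega_n$ the volume of the unit ball in $\R^n$, the area formula gives
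\[
\ell\,(1-2\Lambda\ell)^n\,\cH^n(G_k\cap U)\le\omega_n(\varrho+\ell)^n(\ell+\Lambda\varrho^2).
\]
Taking $\ell=\varrho^{3/2}$ and letting $\varrho\to0$ shows that $\mu_\infty$ has density at most one at $x$. By Allard's theorem \cite{All} and elliptic regularity, $\Sigma$ is a smooth properly embedded self-shrinker, and $\mu_\infty=\cH^n\llcorner\Sigma$. It has polynomial volume growth by \ref{A:mono}.

\emph{Step 2: Classification.} By \eqref{eq:nclimit}, $\nu_x$ is normal to $\Sigma$ at $x$. If $x\cdot\nu_x=0$ at some point, then \eqref{eq:nclimit} shows that $\Sigma$ lies in a hyperplane, so it is that hyperplane. Otherwise the mean curvature of $\Sigma$ vanishes nowhere. By \ref{A:shrinker}, each component of $\Sigma$ is then a sphere or a cylinder. Any two self-shrinking spheres or cylinders intersect, so there is only one component. \qed

\section{Auxiliary computations near the sphere}\label{sec:pert}

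\subsection{Proof of Lemma~\ref{lem:contract}: Contraction at the endpoint rate}
We use the standard splitting into stable and unstable modes. Let $\gamma(\tau):=\|v(\tau)\|_{C^3}+\|\bar v(\tau)\|_{C^3}$. The difference $w$ solves $\partial_\tau w=Lw+\mathcal Bw$, where $\mathcal B$ is a linear operator of second order whose coefficients are $O(\gamma)$ in $C^1$. One integration by parts gives $|\langle\mathcal Bw,f\rangle|\le C\gamma\|w\|_{H^1}\|f\|_{H^1}$. Put
\[
p:=\|\Pi_+w\|^2,\qquad q:=\|\Pi_-w\|^2,\qquad D:=-\langle L\Pi_-w,\Pi_-w\rangle\ge q/n .
\]
Then $\|w\|_{H^1}^2\le C(p+D)$, and so
\[
\tfrac12p'\ge\tfrac12p-C\gamma(p+D),\qquad\tfrac12q'\le-D+C\gamma(p+D).
\]
For small $\eps_0$ it follows that $(p-q)'\ge\frac12p\ge\frac12(p-q)$. Since $p$ is bounded, $p\le q$ at all times. This includes the first claim.

Now $p\le nD$, and hence $\frac12q'\le-(1-C\gamma)D\le-(1-C\gamma)q/n$. Therefore
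\begin{equation}\label{eq:L2decay}
\|w(\tau)\|\le\sqrt2\,\|w(0)\|\exp\Big(-\frac\tau n+C\int_0^\tau\gamma\,d\tau'\Big).
\end{equation}
We first apply \eqref{eq:L2decay} to the pairs $(v,0)$ and $(\bar v,0)$. It shows that $\|v\|+\|\bar v\|\le Ce^{-\tau/2n}$. Interpolation with the $C^4$ bounds shows that $\gamma$ decays exponentially, so $\int_0^\infty\gamma\,d\tau\le C$. Applied to the pair $(v,\bar v)$, estimate \eqref{eq:L2decay} now gives $\|w(\tau)\|\le Ce^{-\tau/n}\|w(0)\|$. Interior estimates for the linear equation on $[\tau-1,\tau]$ turn this into the $C^2$ bound. \qed

\appendix
\section{Auxiliary results on weak mean curvature flow}

\begin{enumerate}[label=(A\arabic*),leftmargin=1cm]
\item\label{A:mono} \emph{Monotonicity} \cite{Hui90,Ilm95,Eck}. Let $\mu$ be an integral Brakke flow whose mass grows at most polynomially. For $X=(x,t)$ let
\[
\rho_X(y,t'):=(4\pi(t-t'))^{-n/2}e^{-|y-x|^2/4(t-t')}.
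\]
Let $f\ge0$ be smooth and bounded with bounded derivatives, and suppose that $(\partial_t-\Delta_\nu)f\le0$ for all unit vectors $\nu$. Then $\int f\rho_X\,d\mu_{t'}$ is nonincreasing in $t'\in[0,t)$. If $X$ lies in the space-time support, its limit as $t'\uparrow t$ is at least $f(X)$. For $f=1$, the decrease controls the space-time integral of $|H+\frac{(y-x)^\perp}{2(t-t')}|^2\rho_X$. Tangent flows are self-similar for negative times. Their slice at time $-1$ is an integral varifold with $H=-\frac12x^\perp$.

\item\label{A:comp} \emph{Compactness} \cite[7.1]{Ilm94}. Let $(\mu^k,\chi^k)$ be varifold-BV solutions with $\mu_0^k(B_R)\le CR^d$ for $R\ge1$. Along a subsequence, $\mu_t^k\rightharpoonup\mu_t$ for all $t\ge0$, and $\mu$ is an integral Brakke flow. By \ref{A:mono}, limits of points of $Z^k$ at positive times lie in the support of $\mu$.

The phases converge as well. Brakke's inequality bounds $\iint|H|^2$ locally, so the transport equation makes $\chi^k$ uniformly $\frac12$-H\"older continuous in time with values in $L^1_{loc}$. By BV compactness, we may assume that $\chi^k\to\chi$ in $L^1_{loc}$, locally uniformly in time. Then $\frac12\sum_i|\nabla\chi_i|\le\mu_t$, and $\chi$ is locally constant off the support of $\mu$ for $t>0$.

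\item\label{A:level} \emph{Level set flow and avoidance} \cite{ES,CGG,Giga}, \cite[Section~10]{Ilm94}. The function $u$ is continuous and $1$-Lipschitz in space, and the sets $\{u\ge a\}$ are compact in space-time. Continuous monotone functions of $u$ are solutions, decreasing limits of subsolutions are subsolutions, and the comparison principle holds. Let $Z$ be the space-time support of an integral Brakke flow. If $\{u(\cdot,t_0)=a\}$ is disjoint from $Z_{t_0}$, then $\{u=a,\,t\ge t_0\}$ is disjoint from $Z$. If $Z$ or a level set of $u$ misses a ball at some time, it misses the corresponding shrinking ball afterwards.

\item\label{A:reg} \emph{Brakke's regularity theorem} \cite{Brakke,KT,Ton}. Suppose that integral Brakke flows converge to a flow that is smooth, embedded and of multiplicity one in a space-time neighborhood of a point $X$ of its support. Then in a smaller neighborhood they are eventually smooth, embedded and of multiplicity one, and they converge smoothly. The unit density assumption of \cite{KT} follows from \ref{A:mono}, because the Gaussian density ratios near $X$ are eventually less than two.

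\item\label{A:exist} \emph{Existence} \cite{ST}. For every bounded open set $A$ with smooth boundary there is a varifold-BV solution with $\mu_0=\cH^n\llcorner\partial A$ and $\chi(\cdot,0)=(\one_A,0,\dots,0,1-\one_A)$.

\item\label{A:outer} \emph{The outer flow and cylindrical points.} There is an integral Brakke flow starting from $\bar\mu_0$ whose space-time support is $\partial\{u\ge0\}$ \cite[Appendix~B]{HW}. It is unit-regular \cite{SW}: it is smooth with multiplicity one near every point of Gaussian density one. All other points of its support are called singular.

Near a cylindrical point, the support is the graph $\{t=a(x)\}$ of a continuous function, $H\neq0$ at the smooth points, and all singular points are cylindrical \cite[Theorem~1.11]{BL}. So either there is an earliest non-cylindrical singular point, at a time $t_*$, or there is none and we put $t_*=\infty$. In $\{t<t_*\}$ we have $\cM=\partial\{u\ge0\}=\partial\{u\le0\}$, by \cite{HW} and \cite[Corollary~1.16]{BL}. The cylindrical points have parabolic Hausdorff dimension at most $n-1$ \cite{W97}.

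\item\label{A:andrews} \emph{Noncollapsing} \cite{And}, \cite[Theorem~2]{ALM}. On a smooth embedded mean curvature flow with second fundamental form $\mathrm{II}$, the function
\[
k(X):=\sup_{Y\ne X}\frac{2|(Y-X)\cdot\nu(X)|}{|Y-X|^2}
\]
is a viscosity subsolution of $\partial_t\Phi=\Delta\Phi+|\mathrm{II}|^2\Phi$. Hence $k\le\Phi$ is preserved for every positive solution $\Phi$. The references treat closed hypersurfaces. Their proof is a computation at a pair of points that realizes the supremum, or at a single point if the supremum is a principal curvature. It applies without change to periodic graphs with periodic $\Phi$: where $k>0$, only points $Y$ at bounded distance from $X$ compete, and $X$ ranges over a compact quotient.

\item\label{A:shrinker} \emph{Mean convex shrinkers} \cite[Theorem~10.1]{CM12}. A connected smooth complete embedded self-shrinker without boundary, with polynomial volume growth and nonnegative mean curvature, is a hyperplane or $\Sph^j(\sqrt{2j})\times\R^{n-j}$ with $1\le j\le n$, up to rotation.

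\item\label{A:BK} \emph{Surfaces in $\R^3$} \cite[Theorems~1.8, 1.9]{BK}. If $d=3$ and no slice $\cM_t$ has interior points, then $\cM=\partial\{u\ge0\}=\partial\{u\le0\}$. Moreover, $\cM$ is a smooth flow outside a set of parabolic dimension at most one.
\end{enumerate}

\end{document}
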